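# Future stability of cosmological Kaluza–Klein spacetimes without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** Branding, Fajman and Kröncke proved that the product of a closed Milne universe with a flat torus is future stable under vacuum perturbations that are invariant along the torus. We remove the invariance assumption, for every closed hyperbolic three-manifold and every flat torus of any dimension. The perturbed spacetimes are future causally geodesically complete and converge to a product of the same type. The massive Kaluza–Klein modes decay like $t^{-3/2}$.

## 1. Introduction

Let $(M,\gamma)$ be a closed connected three-manifold of curvature $-1$, and let $(\mathbb T^q,|dy|^2)$, $q\ge1$, be any flat torus. Put $\Sigma=M\times\mathbb T^q$. The metric
$$\bar g=\eta+|dy|^2,\qquad \eta=-dt^2+t^2\gamma,$$
on $(0,\infty)\times\Sigma$ is flat. Its data at $t=1$ are the metric $\gamma+|dy|^2$ and the second fundamental form $\gamma$.

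### Previous results

Andersson and Moncrief [1] proved future stability of the Milne metric $\eta$. Branding, Fajman and Kröncke [2] proved future stability of $\bar g$ under $\mathbb T^q$-invariant perturbations that are small in $H^4\times H^3$. To my knowledge this is the best previous result for the Einstein equations near $\bar g$.

Dependence on the internal variables has been treated for scalar models. Wang [3] proved global existence for a semilinear wave equation on (closed Milne)$\times S^1$. Chen and Wang [4] did so on (open Milne)$\times K$, with $K$ compact and Ricci-flat. The Einstein–Klein–Gordon system with a fixed mass was treated near $\eta$ by Wang [5] and by Fajman and Wyatt [6].

Over Minkowski space, stability is known for torus-invariant perturbations (Wyatt [7]), for general perturbations of $\mathbb R^{1+3}\times S^1$ (Huneau, Stingo and Wyatt [8]), and for supersymmetric compactifications with at least nine noncompact space dimensions (Andersson, Blue, Wyatt and Yau [9]).

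### The new result

Let $\lambda_1$ be the first positive Laplace eigenvalue of $M$, and set
$$\alpha_M=1-\sqrt{\max(1-\lambda_1,0)}\in(0,1].$$
This is the exponent with which scalar waves on the Milne universe approach constants. We write $\bar\nabla$ for the connection of $\bar g$ and $\langle\cdot\rangle$ for the average over $\mathbb T^q$. Tensors are measured with $dt^2+t^2\gamma+|dy|^2$.

**Theorem.** *Let $0<\alpha<\alpha_M$. There are $N\in\mathbb N$ and $C_*>0$ such that for every $\varepsilon>0$ there is $\varepsilon_0>0$ with the following property. Let $(g_0,k_0)$ be any smooth solution of the vacuum constraint equations on $\Sigma$ with*
$$\|g_0-\gamma-|dy|^2\|_{H^{N+1}}+\|k_0-\gamma\|_{H^N}\le\varepsilon_0 .$$

*(a) The future part of its maximal globally hyperbolic development has the form $([1,\infty)\times\Sigma,g)$ with $|g-\bar g|\le\varepsilon$. It is future causally geodesically complete.*

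*(b) There are a constant $c_\infty>0$ and a translation-invariant metric $\mathfrak f_\infty$ on $\mathbb T^q$ such that*
$$|g-(c_\infty\eta+\mathfrak f_\infty)|\le C_*t^{-\alpha},\qquad |\bar\nabla g|\le C_*t^{-1-\min(\alpha,1/2)},\qquad |\mathrm{Riem}(g)|\le C_*t^{-3/2}.$$

*(c) The non-invariant part satisfies $\sum_{j\le2}|\bar\nabla^j(g-\langle g\rangle)|\le C_*t^{-3/2}$.*

Negative Einstein three-manifolds are hyperbolic, so the backgrounds are exactly those of [2]. No symmetry, spectral gap or arithmetic condition on the torus is assumed. The result appears to be new even for $q=1$. The cost is regularity: $N$ is large, and we do not optimize it.

By Bieberbach's theorem and the covering argument in Section 2, (a) and (b) also hold with any closed flat manifold in place of the torus, $\mathfrak f_\infty$ being a flat metric on it.

### Method

The nonzero Fourier modes in $y$ are Klein–Gordon fields whose masses are determined by the fibre metric. That metric depends on $x\in M$ and converges at a non-integrable rate, which is very slow if $\lambda_1$ is small. The massive modes therefore acquire phases with growing gradients, and ordinary derivatives on $M$ cannot be used to prove their decay.

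We split off a smooth, slowly varying part of the metric and solve its eikonal equation for each Fourier direction. We then commute each mode with vector fields that annihilate both of its phases. Collinear frequencies share the same vector fields. Non-collinear frequencies are never quadratically resonant, and two normal form steps remove their interactions. A crude high-order estimate, with growth rate independent of the order, compensates all derivative losses.

The corrected energies of Section 3 follow [1]. Vector fields and normal forms for Klein–Gordon equations are due to Klainerman [10] and Shatah [11]. Phase corrections for self-gravitating massive fields appear in Ionescu and Pausader [12]. The finite-rank feedback in (4.1) is borrowed from data assimilation [13].

We use without proof the local theory of quasilinear wave systems (existence, uniqueness, Cauchy stability, continuation under $C^2$ bounds), propagation of the wave gauge, and the Sobolev and Moser inequalities [14, 15].

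## 2. The reduced equations

Write $g=\bar g+h$ and impose the wave gauge
$$\mathcal C_c(h):=g^{ab}\big(\bar\nabla_ah_{bc}-\tfrac12\bar\nabla_ch_{ab}\big)=0 .$$
Since $\bar g$ is flat, the vacuum equations reduce to
$$\mathcal R(h):=G^{ab}(h)\bar\nabla_a\bar\nabla_bh+Q(h)(\bar\nabla h,\bar\nabla h)=0,\qquad G^{ab}=g^{ab}/(-g^{00}),\tag{2.1}$$
where $Q(h)$ is bilinear and smooth in $h$. Note that $G^{00}=-1$.

At $t=1$ take unit lapse and zero shift, and determine their time derivatives from $\mathcal C=0$. Then $(h,\partial_th)$ has size $O(\varepsilon_0)$ in $H^{N+1}\times H^N$. The solution of (2.1) satisfies $\mathcal C(h)=0$ and $\mathrm{Ric}(g)=0$.

This construction commutes with finite Riemannian coverings. By uniqueness, solutions with lifted data descend, and so do their limits. We may therefore assume that $M$ is orientable. It then has a global orthonormal frame $e_1,e_2,e_3$, with $[e_i,e_j]=c_{ij}^ke_k$. We identify tensors with their components in the frame
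$$D=(D_a)=(\partial_t,\ t^{-1}e_i,\ \partial_y).$$
An index $y$ stands for any torus index. Put $\tau=\log t$ and $\Gamma=(\partial_\tau,e_1,e_2,e_3)$, and denote $\partial_\tau$ by a dot. Lebesgue and Sobolev norms refer to the fixed metric $\gamma+|dy|^2$.

Let $\nabla$ be the connection of $\gamma$ and $\Delta=\nabla_i\nabla_i$. On frame components,
$$t\bar\nabla_0=\partial_\tau,\qquad t\bar\nabla_i=\nabla_i-B_i,\qquad \bar\nabla_y=\partial_y .$$
Here $B_i$ is the derivation acting on covectors by $(B_iz)_0=z_i$, $(B_iz)_j=\delta_{ij}z_0$, $(B_iz)_y=0$. Hence
$$-t^2\Box_\eta=\partial_\tau^2+2\partial_\tau-\Delta+2B_i\nabla_i-B_iB_i.\tag{2.2}$$
In components,
$$\mathcal R(h)=G^{ab}(h)D_aD_bh+t^{-1}L^a(x,h)D_ah+t^{-2}L'(x,h)+Q(h)(Dh,Dh),\tag{2.3}$$
with smooth coefficients and $L'(x,0)=0$.

Let $\mathcal K$ be the space of tensors $c\eta+\mathfrak f$, where $c\in\mathbb R$ and $\mathfrak f$ is a constant symmetric tensor on the torus. These tensors are parallel. So the linearization of $\mathcal R$ at a small $h\in\mathcal K$ is $\Box_\eta+G^{yy'}(h)\partial_y\partial_{y'}$. Comparing with (2.3) gives
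$$G^{0i}=G^{0y}=G^{iy}=0,\qquad L^0=-3,\qquad L^y=0\qquad\text{for }h\in\mathcal K.\tag{2.4}$$

## 3. Linear estimates for invariant tensors

Let $z$ be a symmetric tensor independent of $y$. Write its four-dimensional part as $f\eta+\mathring z$, with $\mathring z$ trace-free, and set
$$n=\mathring z_{00},\qquad X_i=\mathring z_{0i},\qquad Y_{ij}=\mathring z_{ij}-\tfrac n3\delta_{ij},\qquad \varsigma=f+\tfrac12\textstyle\sum_yz_{yy}.$$
We have $B_i\eta=0$ and
$$(B_i\mathring z)_{00}=2X_i,\qquad (B_i\mathring z)_{0j}=\mathring z_{ij}+n\delta_{ij},\qquad (B_i\mathring z)_{jk}=\delta_{ij}X_k+\delta_{ik}X_j .$$
The linearization of $t\,\mathcal C(z)$ at $0$ therefore has the components
$$\begin{aligned}c_0&=-\dot n-4n+\nabla_iX_i-\dot\varsigma,\\ c_j&=-\dot X_j-4X_j+\nabla_i\mathring z_{ij}-\nabla_j\varsigma,\\ c_y&=-\dot z_{0y}-3z_{0y}+\nabla_iz_{iy}.\end{aligned}$$

For a covector $c$, let $\mathsf Sc$ be the tensor with $n=4c_0$, $X_j=2c_j$, $z_{0y}=2c_y$, and with $f,Y,z_{iy},z_{yy'}$ zero. Define
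$$\mathcal E(z)=-t^2\mathcal R(z)-\mathsf S\big(t\,\mathcal C(z)\big).$$
This is a quasilinear wave operator on $\mathbb R_\tau\times M$ with no explicit dependence on $\tau$. It vanishes on $\mathcal K$.

Let $\mathsf L$ be its linearization at $0$. By (2.2), each block of $\mathsf L$ is $\partial_\tau^2+2d\,\partial_\tau+\mathsf M$ plus a coupling term:

| block | $d$ | $\mathsf M$ | coupling term |
|---|---|---|---|
| $f,\ z_{yy'}$ | $1$ | $-\Delta$ | $0$ |
| $n$ | $3$ | $8-\Delta$ | $4\dot\varsigma$ |
| $X$ | $2$ | $2-\Delta$ | $2\nabla(n+\varsigma)$ |
| $Y$ | $1$ | $-2-\Delta$ | trace-free part of $2(\nabla_iX_j+\nabla_jX_i)$ |
| $z_{0y}$ | $2$ | $3-\Delta$ | $0$ |
| $z_{iy}$ | $1$ | $-1-\Delta$ | $2\nabla_iz_{0y}$ |

Commuting derivatives gives the Bochner identities
$$\int\nabla_iX_j\nabla_jX_i=\|\mathrm{div}X\|^2+2\|X\|^2,\qquad \int\nabla_iY_{jk}\nabla_jY_{ik}=\|\mathrm{div}Y\|^2+3\|Y\|^2 .$$
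So $-\Delta\ge2$ on one-forms and $-\Delta\ge3$ on trace-free symmetric tensors. Thus $\mathsf M\ge2d-1$ in every row except the first.

Let $\Pi$ project $f$ and $z_{yy'}$ onto the eigenfunctions of $-\Delta$ with eigenvalue less than $1$, and annihilate the other blocks. Then $\mathsf M+\Pi\ge2d-1$ in every row.

Let $\bar z\in\mathcal K$ be given by the means of $f$ and $z_{yy'}$ over $M$. Put
$$\|z\|_{(s)}=\|z\|_{H^{s+1}}+\|\dot z\|_{H^s},\qquad [z]_{(s)}=\|z-\bar z\|_{H^{s+1}}+\|\dot z\|_{H^s}.$$

**Lemma 1.** *Let $\mathsf R=\mathsf r^{ab}\Gamma_a\Gamma_b+\mathsf r^a\Gamma_a+\mathsf r$, where the $\mathsf r^{ab}=\mathsf r^{ba}$ are real scalars, $\mathsf r^{00}=0$, and $\mathsf r^a,\mathsf r$ are matrices. Put $s'=\max(s,3)$. Suppose that $\|\mathsf r^{ab}\|_{(s')}+\|(\mathsf r^a,\mathsf r)\|_{H^{s'}}$ is uniformly small, depending on $s$ and $\alpha'$.*

*(i) If $0\le s\le2$, $0<\alpha'<1$ and $(\mathsf L+\Pi+\mathsf R)z=F$, then*
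$$\|z(\tau)\|_{(s)}\lesssim e^{-\alpha'\tau}\|z(0)\|_{(s)}+\int_0^\tau e^{-\alpha'(\tau-\tau')}\|F\|_{H^s}\,d\tau'.$$

*(ii) If $s\ge2$ is even, $0<\alpha'<\alpha_M$, $\mathsf r\mathcal K=0$ and $(\mathsf L+\mathsf R)z=F$, the same estimate holds with $[\cdot]_{(s)}$ in place of $\|\cdot\|_{(s)}$.*

*Proof.* For one block $\ddot z+2d\dot z+\mathsf Mz=F$, put
$$E=\|\dot z+\alpha'z\|^2+\big((\mathsf M-\alpha'(2d-\alpha'))z,z\big)_{L^2}.$$
Direct differentiation gives
$$\dot E=-2\alpha'E-4(d-\alpha')\|\dot z+\alpha'z\|^2+2(F,\dot z+\alpha'z)_{L^2}.$$

In case (i), include $\Pi$ in $\mathsf M$. Then $E$ is coercive, because $\alpha'(2d-\alpha')<2d-1$. In case (ii), $E$ is coercive on the mean-free part of the first row, because $\alpha'(2-\alpha')<\lambda_1$. For the means we use the energy $|\dot{\bar z}|^2$.

For even $s$, apply this to $(1-\Delta)^{s/2}z$, with a slightly larger admissible $\alpha'$. The coupling is triangular and bounded by the energies of earlier rows. Adding the energies with rapidly decreasing weights makes its contribution an arbitrarily small multiple of the total.

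To include $\mathsf R$, subtract $\int\mathsf r^{ij}\nabla_iz\cdot\nabla_jz$ from each commuted energy, and integrate by parts in the second-order terms. The remaining terms and the commutators are bounded by a small multiple of the energy. In (ii) this uses that $\mathsf Rz$ contains no undifferentiated $\bar z$.

Gronwall's inequality proves the claims for even $s$. Interpolating the propagator between $s=0$ and $s=2$ completes (i). ∎

## 4. The bootstrap and a crude estimate

Let $m_0\ge10$ be an absolute integer, specified in Section 5. Set
$$\delta=\frac\alpha4,\qquad\theta=\frac\delta2,\qquad\nu=\frac\delta{m_0},\qquad\kappa=\min\Big\{\frac{\theta\nu}4,\frac{1-\alpha}2\Big\},\qquad\Lambda=t^\nu .$$
We then choose, in this order, $N$ large and even, $\varepsilon$ small, and $\varepsilon_0$ small.

**Constants denoted by $C$ are independent of $N$.** Constants implicit in $\lesssim$ may depend on $N$. Neither kind depends on $\varepsilon$, $\varepsilon_0$, the time interval, or Fourier frequencies.

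Write $h=u+\phi$ with $u=\langle h\rangle$. Fix $\varphi\in C_c^\infty(1,2)$ with integral one, and a smooth cutoff $\zeta$ equal to $0$ for $\tau\le2$ and to $1$ for $\tau\ge3$. Using the scalar heat operator on each component, define
$$Jz(\tau)=\zeta(\tau)\,e^{\Lambda^{-2}\Delta}\int\varphi(s)\,z(\tau-s/\Lambda)\,ds .$$
Define invariant tensors $v$ and $r$ by
$$\mathcal E(v)=\Pi Jr,\qquad r=u-v,\qquad v=\dot v=0\ \text{ at }\tau=0.\tag{4.1}$$
The source depends only on times up to $\tau-1/\Lambda$. So (4.1) is solved by a succession of ordinary Cauchy problems, for as long as $h$ exists and $v$ stays small.

We assume that $h$ and $v$ exist on $[1,t_*]$, with $t_*\ge2$, and satisfy there
$$|h|\le\varepsilon,\qquad |Dh|+|D^2h|\le\varepsilon t^{-1-\delta},\tag{B1}$$
$$|\phi|\le t^{-3/2+\kappa},\tag{B2}$$
$$\|r\|_{(1+\theta)}\le\varepsilon t^{-1+\kappa}.\tag{B3}$$

Put $\mu=t^{\delta-1}$, $T'=(\mu e_i,\partial_y)$ and $T=(\partial_t,T')$. For a function $f$, let $n_j$ be the supremum of $\sum_{|I|\le j}\|T^If\|_{L^p}$ over a unit $t$-interval. Taylor's formula along the flows of the fields $T$ gives $n_j^2\lesssim n_{j-1}n_{j+1}$. Hence
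$$n_j\lesssim n_0^{1-j/l}\,n_l^{\,j/l}\qquad(0\le j\le l).\tag{4.2}$$

**Lemma 2.** *For $|I|\le N/2$ we have $|T^Ih|\lesssim\varepsilon_0t^C$.*

*Proof.* Let $\|f\|_{k,\mu}=\sum_{|I|\le k}\|T'^If\|_{L^2}$. Up to a common volume factor, these are the Sobolev norms of $\mu^{-2}\gamma+|dy|^2$. These metrics have uniformly bounded geometry, so elliptic and Moser estimates hold uniformly in $t$. In particular, for $|I|\le N$,
$$\|[T'^I,f]z\|_{L^2}\lesssim\|T'f\|_{L^\infty}\|z\|_{N-1,\mu}+\|T'f\|_{N-1,\mu}\|z\|_{L^\infty}.\tag{4.3}$$

Let $\Delta_x,\Delta_y$ be the scalar Laplacians, and put $H=G(h)-G(0)$. After changing $L^i$ by a function of $x$, the principal part of (2.3) becomes
$$\Box_h=-\partial_t^2+t^{-2}\Delta_x+\Delta_y+H^{ab}D_aD_b .$$
By (B1), the energy $E[f]=\|\partial_tf\|^2+\sum_{a,b\ne0}\int G^{ab}D_af\cdot D_bf$ satisfies
$$\partial_tE\le Ct^{-1}E+CE^{1/2}\|\Box_hf\|_{L^2}.$$
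With $\Delta_{jl}=\Delta_x^j\Delta_y^l$, define
$$\mathbf E^2=t^{-2}\|h\|_{L^2}^2+\sum_{2j+2l\le N}\mu^{4j}E[\Delta_{jl}h].$$
Then $\|Dh\|_{N,\mu}\lesssim\mathbf E$, $\|T'h\|_{N-1,\mu}\lesssim t^\delta\mathbf E$ and $\|h\|_{N,\mu}\lesssim t\mathbf E$. The weights $\mu^{4j}$ are nonincreasing.

We list the terms of $\Box_h\Delta_{jl}h$ and bound their $L^2$ norms after multiplication by $\mu^{2j}$.

1. The term $[\Delta_{jl},H^{ab}]D_aD_bh$ contributes $\lesssim\varepsilon t^{-1}\mathbf E$. This follows from (4.3), using $H^{00}=0$, $|T'H|\lesssim\varepsilon t^{-1}$ and $|D^2h|\le\varepsilon t^{-1-\delta}$.
2. The operator $t\mu^{2j}[\Delta_{jl},D_a]$ has order at most $N$ in $T'$, with bounded coefficients and no term of order zero. So $H^{ab}[\Delta_{jl},D_aD_b]h$ contributes $\lesssim\varepsilon t^{-1}\mathbf E$.
3. By the product estimate, $Q(h)(Dh,Dh)$ and $t^{-1}(L^a(x,h)-L^a(x,0))D_ah$ contribute $\lesssim\varepsilon t^{-1}\mathbf E$.
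4. The term $t^{-1}L^a(x,0)D_a\Delta_{jl}h$ contributes at most $Ct^{-1}\mu^{2j}E[\Delta_{jl}h]^{1/2}$. The commutator $t^{-1}[\Delta_{jl},L^a(x,0)D_a]h$ contributes $\lesssim t^{\delta-2}\mathbf E$, by the description in item 2 and because a derivative of $L^a(x,0)$ gains a factor $\mu$.
5. The term $t^{-2}\Delta_{jl}L'(x,h)$ contributes at most $Ct^{-1}\mathbf E$ if $j=l=0$. Otherwise it contributes $\lesssim t^{-2}(\mu\|h\|_{N,\mu}+\|T'h\|_{N-1,\mu})\lesssim t^{\delta-2}\mathbf E$.

Thus, for some $K_N$ depending on $N$,
$$\partial_t\mathbf E\le\big(Ct^{-1}+K_N\varepsilon t^{-1}+K_Nt^{\delta-2}\big)\mathbf E .$$
Taking $K_N\varepsilon\le1$ gives $\mathbf E\lesssim\varepsilon_0t^C$. Sobolev embedding costs $\mu^{-3/2}$, which proves the claim for spatial derivatives.

Finally, $(h,Dh)$ is bounded and solves a first-order evolution system in $T'$. Its mixed derivatives of order $k$ are therefore sums of products of spatial derivatives of total order at most $k$, with bounded coefficients. By (4.2) for spatial derivatives, these products obey the same bound. ∎

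### Order notation

Let $f_\xi$ denote the Fourier component of $f$ with frequency $\xi$, including the factor $e^{i\xi\cdot y}$. We consider families of functions indexed by at most two frequencies. Let $\Xi$ be one plus the sum of the lengths of these frequencies.

A family on $[1,t']\times\Sigma$, with $2\le t'\le t_*$, is *tame* if for some $C$
$$\Xi^k|T^If|\lesssim t^C\qquad\text{whenever }k+|I|\le N/C .$$
By Lemma 2, $h$ is tame. Tameness is preserved by products, by $T$ and $\Gamma$, by taking Fourier components, and by summing over frequencies. By (4.2), a smooth function of finitely many bounded tame functions is tame.

We write
$$f=O_p(t^a)\quad\text{if $f$ is tame and }\ \|f(t)\|_{L^p}\lesssim t^{a+C/N}.$$
Hölder's inequality applies to this notation. Interpolation, by (4.2) and in the weight $\Xi$, gives two further rules.

- **(R1)** The class $O_p(t^a)$ is preserved by $T$, by $D$, by multiplication by fixed powers of $\Xi$, and by summation over frequencies.
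- **(R2)** If $f=O_2(t^a)$ is independent of $y$, then $\|f\|_{H^s}\lesssim t^{a+s(1-\delta)+C/N}$ for $0\le s\le3$.

These rules are used a number of times that does not depend on $N$. We choose $N$ so large that every resulting loss $C/N$ is less than $\kappa/4$.

## 5. The slow background and its phases

Set $U=v+Jr$ and $\rho=r-Jr$, so that $u=U+\rho$.

**Lemma 3.** *We have $|v|+|U|\lesssim\varepsilon$ and $[v]_{(N+2)}\lesssim\varepsilon t^{-\alpha}$. For $z\in\{v,U\}$,*
$$\mathrm{dist}(z,\mathcal K)\lesssim\varepsilon t^{-\alpha},\qquad|\Gamma^Iz|\lesssim\varepsilon t^{-\alpha}\Lambda^{|I|}\quad(1\le|I|\le N).$$

*Proof.* By (B3), the smoothing properties of $J$, and $H^2(M)\subset L^\infty$,
$$|\Gamma^IJr|\lesssim\varepsilon t^{-1+\kappa}\Lambda^{|I|}.\tag{5.1}$$
Since $\Pi$ has finite rank, spatial derivatives of $\Pi Jr$ cost no power of $\Lambda$.

Every nonlinear term of $\mathcal E(v)$ contains a factor $t\bar\nabla v$ or $t^2\bar\nabla^2v$. So $\mathcal E(v)=(\mathsf L+\mathsf R)v$ with $\mathsf R$ as in Lemma 1(ii), as long as $\|v\|_{(N+2)}$ is small. Since $1-\kappa>\alpha$, that lemma gives $[v]_{(N+2)}\lesssim\varepsilon t^{-\alpha}$. Integrating $\dot{\bar v}$ gives $|\bar v|\lesssim\varepsilon$. By continuity, these bounds hold on $[1,t_*]$.

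Now solve (4.1) for $\ddot v$ and differentiate. The terms other than $\Pi Jr$ vanish when $v\in\mathcal K$ and its derivatives are zero. Induction on $j$ gives
$$|\partial_\tau^je^Iv|\lesssim\varepsilon t^{-\alpha}\Lambda^{(j-1)_+}\qquad(1\le j+|I|\le N).$$
Together with (5.1), this proves the lemma. ∎

In particular $v$, $r$, $U$ and $\rho$ are tame.

Put $V=(t^{-\delta}\partial_\tau,e_i)$. Let $\mathcal H$ be the class of functions $\varrho(t,x)$ with
$$V^I\varrho=O_2(t^{-1-3\kappa})\qquad(|I|\le2).$$
Sobolev embedding and the identity $\partial_t=t^{\delta-1}V_0$ give
$$\varrho=O_\infty(t^{-1-3\kappa}),\qquad V\varrho=O_6(t^{-1-3\kappa}),\qquad D\varrho=O_2(t^{-3/2}).\tag{5.2}$$
By (5.2) and (R1), $\mathcal H$ is closed under products and under $D$.

**Lemma 4.** *The components of $\rho$ belong to $\mathcal H$. If $\mathcal F$ is smooth and $jz=(z,Dz,D^2z)$, then*
$$\mathcal F(x,t^{-1},ju)-\mathcal F(x,t^{-1},jU)\in\mathcal H .$$

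*Proof.* Let $\tau\ge3$; for $\tau\le3$ the next bound follows directly from (B3). The difference $r(\tau)-r(\tau-s/\Lambda)$ has size $t^{-1+\kappa}\Lambda^{-1}$ in $H^{1+\theta}$ and $t^{-1+\kappa}$ in $H^{2+\theta}$. Also, $1-e^{\Lambda^{-2}\Delta}:H^{2+\theta}\to H^2$ has norm $\lesssim\Lambda^{-\theta}$. Hence
$$\|\rho\|_{H^2}\lesssim t^{-1+\kappa}\Lambda^{-\theta}\le t^{-1-3\kappa}.$$

Expand $\mathcal R(u+\phi)=0$ and $\mathcal C(u+\phi)=0$ about $u$ and average over the torus. The linear terms drop out, and (B2) gives $\mathcal E(u)=O_\infty(t^{-1+2\kappa})$. Subtracting (4.1) and using (B1) and (B3), we get $\ddot r=O_2(t^{-1+2\kappa})$.

With (5.1), this gives $\Gamma^I\rho=O_2(t^{-1+2\kappa+2\nu})$ for $|I|\le2$. Each $V_0$ carries a factor $t^{-\delta}$, and $5\kappa+2\nu<\delta$. So $\rho\in\mathcal H$.

The last claim follows from $j\rho\in\mathcal H$, the chain rule and (5.2). ∎

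From now on $G=G(U)$. For a unit covector $\omega$ on the torus and small $p\in\mathbb R^3$, let $\lambda^\pm(U,\omega,p)\approx\pm1$ be the two values of $\lambda$ for which the covector $(\lambda,p,\omega)$ is $G$-null.

**Lemma 5.** *The equations*
$$\partial_tS^\pm=\lambda^\pm(U,\omega,p^\pm),\qquad p_i^\pm=D_iS^\pm,\qquad S^\pm|_{t=1}=0$$
*have smooth solutions on $[1,t_*]\times M$. Uniformly in $\omega$,*
$$|\Gamma^Ip^\pm|\lesssim\varepsilon t^{-3\delta}\Lambda^{|I|}\qquad(|I|\le N-1).$$
*The same bound holds for $\Gamma^I\lambda^\pm$ if $|I|\ge1$.*

*Proof.* Differentiating the equation gives $\dot p_i+p_i=e_i\lambda$, that is,
$$(\partial_\tau-\lambda_{p_j}e_j+1)p_i=\lambda_U\cdot e_iU+\lambda_{p_j}c_{ij}^kp_k.\tag{5.3}$$
Let $\mathsf m=\max_{|I|\le N-1}\Lambda^{-|I|}\|e^Ip\|_{L^\infty}$. By (2.4), $\lambda_p=0$ when $U\in\mathcal K$ and $p=0$. So while $\mathsf m$ is small,
$$|e^I\lambda_p|\lesssim\Lambda^{|I|}(\mathsf m+\varepsilon t^{-4\delta}).$$
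Commute (5.3) with $e^I$ and integrate along characteristics. This gives
$$\mathsf m(\tau)\lesssim\int_0^\tau e^{-(\tau-\tau')}\big(\varepsilon e^{-3\delta\tau'}+e^{\nu\tau'}\mathsf m^2\big)\,d\tau' .$$
Since $\nu<3\delta<1$, a continuity argument yields $\mathsf m\lesssim\varepsilon t^{-3\delta}$. In particular the spatial $C^2$ norm of $S$ stays finite, so the classical solution continues. Time derivatives are estimated inductively from $\dot p_i=e_i\lambda-p_i$. ∎

For $\xi\ne0$ and $\omega=\xi/|\xi|$, define
$$\Phi_\xi^\pm=|\xi|(\omega\cdot y+S^\pm),\qquad\ell_\xi^\pm=D\Phi_\xi^\pm .$$
The covectors $\ell_\xi^\pm$ are $G$-null. Uniqueness in Lemma 5 gives
$$\Phi_{-\xi}^\pm=-\Phi_\xi^\mp.\tag{5.4}$$

Define the real vector fields
$$Z_i=e_i+t\beta_i\partial_t+t\beta_i'\,\omega\cdot\partial_y,\qquad\beta_i=-\frac{p_i^+-p_i^-}{\lambda^+-\lambda^-},\qquad\beta_i'=-p_i^+-\beta_i\lambda^+ .$$
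They are the unique fields of this form with $Z_i\Phi_\xi^+=Z_i\Phi_\xi^-=0$. By (5.4), **they depend only on the line $\mathbb R\xi$.**

### Slow coefficients

A family $c(t,x)$ is *slow*, written $c\in\mathcal S$, if
$$|\Gamma^Ic|\lesssim\Xi^{C(1+|I|)}\Lambda^{(|I|-m)_+}\qquad(|I|\le N/C).$$
For fixed $m$ this class is an algebra. It contains $1/c$ if it contains $c$ and $|c|\gtrsim\Xi^{-C}$. Multiplication by a slow function preserves $O_p(t^a)$.

Since $\Lambda^{m_0}=t^\delta$, Lemmas 3 and 5 give, with $m=m_0$,
$$G,\ \ell^\pm\in\mathcal S,\qquad \Gamma U,\ \Gamma\ell^\pm,\ \ell_i^\pm,\ \beta_i,\ \beta_i',\ G^{0i},\ G^{0y},\ G^{iy}\in t^{-\delta}\mathcal S.\tag{5.5}$$
More generally, a smooth function of $(x,U)$ that vanishes for $U\in\mathcal K$ lies in $t^{-\delta}\mathcal S$.

Applying $\Gamma$ lowers $m$ by one. Sections 6–8 use a fixed finite list of operator identities, in which coefficients are differentiated a bounded number of times. That number is independent of all parameters. We take $m_0$ larger than it and suppress $m$.

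## 6. Operators on one massive mode

On functions of frequency $\xi\ne0$, the operator $\partial_y=i\xi$ is a slow coefficient. Let $\mathcal O$ and $\mathcal O_T$ be the algebras of scalar differential operators with slow coefficients generated by $D$ and by $T$, respectively. Systems are treated entry by entry.

We have $\mathcal O\subset\mathcal O_T$, and both algebras preserve $O_p(t^a)$. Checking on generators gives
$$[\mathcal O,\mathcal O]\subset t^{-1}\mathcal O,\qquad Z_i\in e_i+t^{1-\delta}\mathcal O\subset t^{1-\delta}\mathcal O_T,\qquad[Z_i,t^a\mathcal O_T]\subset t^a\mathcal O_T.\tag{6.1}$$

Define
$$Pf=(D_a+\mathrm{div}D_a)(G^{ab}D_bf),\qquad\pi^\pm=\frac{\partial_t-i\ell_0^\mp}{i(\ell_0^\pm-\ell_0^\mp)},\qquad\sigma^\pm(A)=e^{-i\Phi^\pm}A\big(e^{i\Phi^\pm}\big).$$
Here $\mathrm{div}D_i=t^{-1}\mathrm{div}_\gamma e_i$, and the other divergences are zero.

We have $\pi^++\pi^-=1$, $\pi^\pm e^{i\Phi^\pm}=e^{i\Phi^\pm}$ and $\pi^\pm e^{i\Phi^\mp}=0$. Also $\sigma^\pm(\mathcal O)\subset\mathcal S$. The eikonal equation and (5.5) give
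$$\sigma^\pm(P)=i(D_a+\mathrm{div}D_a)(G^{ab}\ell_b^\pm)\in t^{-1-\delta}\mathcal S.\tag{6.2}$$

Let $\mathcal J$ be the left ideal of $\mathcal O$ generated by
$$t^{-1},\qquad t^{-1}Z_1,\ t^{-1}Z_2,\ t^{-1}Z_3,\qquad P.$$
By (6.1) it is two-sided, and $\mathcal O/\mathcal J$ is commutative. Moreover $\sigma^\pm(\mathcal J)\subset t^{-1}\mathcal S$.

**Lemma 6 (division).** *Every $A\in\mathcal O$ satisfies $A\equiv\sigma^+(A)\pi^++\sigma^-(A)\pi^-$ modulo $\mathcal J$. In particular,*
$$(D_a-i\ell_a^\pm)\pi^\pm\in\mathcal J.\tag{6.3}$$

*Proof.* Modulo $\mathcal J$ we have $D_j\equiv-\beta_j\partial_t-i|\xi|\beta_j'$. Substituting this turns $A$ into a polynomial in $\partial_t$. It turns $P$ into a quadratic polynomial whose leading coefficient is close to $-1$.

Division gives $A\equiv c_+\pi^++c_-\pi^-$ with $c_\pm\in\mathcal S$. Applying $\sigma^\pm$ shows that $c_\pm-\sigma^\pm(A)\in t^{-1}\mathcal S$. Finally, the operator in (6.3) annihilates both $e^{i\Phi^+}$ and $e^{i\Phi^-}$. ∎

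**Lemma 7.** *Let $f$ have frequency $\xi\ne0$.*

*(i) Energy estimate:*
$$\|f(t)\|_{L^2}+\|Df(t)\|_{L^2}\lesssim\|Df(1)\|_{L^2}+\int_1^t\|Pf\|_{L^2}\,dt'.$$

*(ii) Commutation: for $|I|\le2$,*
$$PZ^I\in\sum_{|I'|\le|I|}\big(\mathcal O_TZ^{I'}P+t^{-1-\delta}\mathcal O_TZ^{I'}\big).$$

*(iii) Sobolev inequality: let $(p,p^*)=(2,6)$ or $(6,\infty)$, and $A\in\mathcal O$. There are finitely many $A'\in\mathcal O$ such that*
$$\|Af\|_{L^{p^*}}\lesssim\sum_{A'}\Big(\sum_{|I|\le1}\|A'Z^If\|_{L^p}+t\|A'Pf\|_{L^p}\Big).$$

*Proof.* (i) Let $E=\|\partial_tf\|^2+\sum_{a,b\ne0}(G^{ab}D_af,D_bf)_{L^2}$. Integrate by parts, using $[\partial_t,D_i]=-t^{-1}D_i$ and (5.5). This gives
$$\partial_tE=-2\,\mathrm{Re}(Pf,\partial_tf)_{L^2}-2t^{-1}(G^{ij}D_if,D_jf)_{L^2}+O(t^{-1-\delta})E .$$
The middle term is nonpositive. Also $E\gtrsim\|f\|^2+\|Df\|^2$, since nonzero frequencies are bounded away from zero. Gronwall's inequality proves (i).

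(ii) By (6.1), $[Z_i-e_i,P]\in t^{-\delta}\mathcal O$. By (5.5),
$$[e_i,P]\in\sum_{j,k}\mathcal S D_jD_k+t^{-\delta}\mathcal O .$$
Substitute $D_j=t^{-\delta}T_j$ and $D_k\in t^{-1}Z_k+t^{-\delta}\mathcal O$. We obtain
$$[Z_i,P]=t^{-1-\delta}\sum_{j,k}c_{jk}T_jZ_k+t^{-\delta}A,\qquad c_{jk}\in\mathcal S,\quad A\in\mathcal O .$$
Apply this identity to $e^{i\Phi^\pm}$, which is annihilated by each $Z_k$. By (6.2),
$$t^{-\delta}\sigma^\pm(A)=Z_i\big(\sigma^\pm(P)\big)\in t^{-1-\delta}\mathcal S .$$
Lemma 6 now gives $A\in\mathcal J$. This proves (ii) for $|I|=1$. Commuting once more and using (6.1) proves it for $|I|=2$.

(iii) Write $Af=\pi^+Af+\pi^-Af$. The functions $e^{-i\Phi^\pm}\pi^\pm Af$ are independent of $y$. By (6.3),
$$e_j\big(e^{-i\Phi^\pm}\pi^\pm Af\big)=e^{-i\Phi^\pm}\,t\,(D_j-i\ell_j^\pm)\pi^\pm Af\in e^{-i\Phi^\pm}\,t\,\mathcal Jf .$$
Now use $W^{1,p}(M)\subset L^{p^*}(M)$. ∎

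## 7. Decay of the massive modes

Put $\psi=t^{3/2}\phi$. By (B2), $\psi=O_\infty(t^\kappa)$. Define
$$\mathcal L=t^{3/2}\mathcal R'(u)\,t^{-3/2},\qquad\mathcal B(\psi,\psi')=\tfrac12t^3\mathcal R''(u)(t^{-3/2}\psi,t^{-3/2}\psi').$$
Taylor expansion of (2.1) about $u$ gives, for $\xi\ne0$,
$$\mathcal L\psi_\xi+t^{-3/2}\sum_{\xi_1+\xi_2=\xi}\mathcal B(\psi_{\xi_1},\psi_{\xi_2})=t^{-3}\mathcal N_\xi.\tag{7.1}$$
The cubic remainder $\mathcal N$ is $O_\infty(t^{3a})$ whenever $\psi=O_\infty(t^a)$. All frequencies in the sum are nonzero.

By Lemma 4, replacing $u$ by $U$ changes the coefficients of $\mathcal L$ and $\mathcal B$ by elements of $\mathcal H$. At $U$ the coefficients are slow. Now use (2.3), (2.4), (5.5) and the identity
$$t^{3/2}(\partial_t^2+3t^{-1}\partial_t)t^{-3/2}=\partial_t^2-\tfrac34t^{-2}.$$
They give
$$\mathcal L-P\in t^{-1}\sum_i\mathcal SD_i+t^{-1-\delta}\mathcal O+\mathcal H\mathcal O ,$$
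where a product of classes means finite sums of products. Consequently,
$$\mathcal L-P\in t^{-1}\mathcal O+\mathcal H\mathcal O\qquad\text{and}\qquad\mathcal L-P\in t^{-1-\delta}\mathcal O_T+\mathcal H\mathcal O.\tag{7.2}$$
In particular, (7.1) and (5.2) imply
$$P\psi_\xi=O_\infty(t^{-1-2\kappa}).\tag{7.3}$$

### Normal forms

Let $\mathcal A=\mathcal O+\mathcal H\mathcal O$. This is an algebra preserving $O_p(t^a)$. The set $\mathcal I=\mathcal J+\mathcal H\mathcal O$ is a two-sided ideal in it. Put $\mathcal I^0=\mathcal A$.

For a pair $(\xi_1,\xi_2)$, let $\mathcal Q^k$ consist of the finite sums of products
$$(A_1\psi_{\xi_1})(A_2\psi_{\xi_2}),\qquad A_l\in\mathcal I^{k_l},\quad k_1+k_2=k,$$
and of vectors with such entries. Each factor involves one component of $\psi$ and the ideal belonging to its own frequency. Slow coefficients may depend on both frequencies. Their polynomial growth is absorbed by the two factors, by (R1).

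By the Leibniz rule, $\mathcal A$ preserves $\mathcal Q^k$, and $t^{-1}\mathcal O+\mathcal H\mathcal O$ maps $\mathcal Q^k$ into $\mathcal Q^{k+1}$.

Inserting $1=\pi^++\pi^-$ in both factors splits an element of $\mathcal Q^k$ into terms
$$F=(\pi^{\iota_1}A_1\psi_{\xi_1})(\pi^{\iota_2}A_2\psi_{\xi_2}),\qquad\iota_l\in\{+,-\}.$$
Write $\ell_l=\ell_{\xi_l}^{\iota_l}$, and let $c$ be slow. By (6.3), $D_a(cF)\equiv i(\ell_1+\ell_2)_a\,cF$ modulo $\mathcal Q^{k+1}$. Since $\ell_1$ and $\ell_2$ are null,
$$P(cF)\equiv-2G(\ell_1,\ell_2)\,cF\pmod{\mathcal Q^{k+1}}.\tag{7.4}$$

**Lemma 8.** *If $\xi_1,\xi_2$ are not collinear, there is $W_{\xi_1\xi_2}\in\mathcal Q^0$ with*
$$t^{3/2}\mathcal L\big(t^{-3/2}W_{\xi_1\xi_2}\big)+\mathcal B(\psi_{\xi_1},\psi_{\xi_2})\in\mathcal Q^2 .$$

*Proof.* In a $G$-orthonormal basis close to the standard one, write $\ell_l=a_l(1,\mathbf n_l)$, where $|\mathbf n_l|=1$ and $|a_l|\simeq|\xi_l|$. Then
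$$|G(\ell_1,\ell_2)|=\tfrac12|a_1a_2||\mathbf n_1-\mathbf n_2|^2,\qquad|\ell_1\wedge\ell_2|\lesssim|a_1a_2||\mathbf n_1-\mathbf n_2| .$$
The torus component of $\ell_1\wedge\ell_2$ is $\xi_1\wedge\xi_2$, a nonzero element of a fixed lattice. Hence, for all signs,
$$|G(\ell_1,\ell_2)|\gtrsim\frac{|\xi_1\wedge\xi_2|^2}{|\xi_1||\xi_2|}\gtrsim\Xi^{-2}.$$
So $1/G(\ell_1,\ell_2)$ is slow.

By (7.2), the congruence (7.4) also holds with $\tilde{\mathcal L}=t^{3/2}\mathcal Lt^{-3/2}$ in place of $P$. Given $F_k\in\mathcal Q^k$, split it as above and divide each term by $2G(\ell_1,\ell_2)$. This produces $W_k\in\mathcal Q^k$ with
$$F_{k+1}:=\tilde{\mathcal L}W_k+F_k\in\mathcal Q^{k+1}.$$
Start from $F_0=\mathcal B(\psi_{\xi_1},\psi_{\xi_2})$ and take $W_{\xi_1\xi_2}=W_0+W_1$. ∎

Define
$$w_\xi=t^{-3/2}\sum_{\substack{\xi_1+\xi_2=\xi\\ \xi_1\wedge\xi_2\ne0}}W_{\xi_1\xi_2},\qquad\chi_\xi=\psi_\xi-w_\xi .$$
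We often omit the subscript $\xi$. We have $w=O_\infty(t^{-3/2+2\kappa})$, so (7.3) gives
$$P\chi=O_\infty(t^{-1-2\kappa}).\tag{7.5}$$

Write $f\in\mathcal X(t^a)$ if
$$f=O_\infty(t^a),\qquad Z_if=O_4(t^a),\qquad Z_iZ_jf=O_2(t^a).$$
By (6.1), $\mathcal O_T$ preserves this class. For a common family of fields $Z$, the Leibniz rule gives $\mathcal X(t^a)\mathcal X(t^{a'})\subset\mathcal X(t^{a+a'})$. On functions independent of $y$ we have $Z_i=V_i+t^\delta\beta_iV_0$. Therefore $\mathcal H\subset\mathcal X(t^{-1-3\kappa})$, for every line of frequencies.

**Proposition 9.** *On $[1,t_*]$ we have $\|A\psi_\xi\|_{L^\infty}\lesssim1$ for each $A\in\mathcal O$. Moreover,*
$$\chi\in\mathcal X(1),\qquad w=O_\infty(t^{-3/2}),\qquad\mathcal I\psi=O_6(t^{-1}),$$
$$Z^IP\chi=O_2(t^{-1-3\kappa})\quad(|I|\le2).$$

*Proof.* Let
$$\mathsf n(t)=\sup_\xi\sum_{|I|\le2}\|PZ^I\chi_\xi\|_{L^2}.$$
By Lemma 2 and the construction of $w$, this function is continuous and $\mathsf n\lesssim\varepsilon_0t^C$. Suppose that
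$$\mathsf n(t)\le t^{-1-\kappa}\quad\text{on }[1,t'],\qquad2\le t'\le t_* .\tag{7.6}$$
This holds for $t'=2$ if $\varepsilon_0$ is small. We prove the assertions on $[1,t']$ and improve (7.6).

*Step 1: bounds for $\chi$.* By (R1), $\Xi^k\|PZ^I\chi\|_{L^2}$ has a uniformly bounded time integral for each fixed $k$. Lemma 7(i) gives
$$\Xi^k\big(\|Z^I\chi\|_{L^2}+\|\partial_tZ^I\chi\|_{L^2}\big)\lesssim1\qquad(|I|\le2).$$
In particular $D_iZ^I\chi=t^{-\delta}T_iZ^I\chi=O_2(t^{-\delta})$.

Division by $P$ writes any $A\in\mathcal O$ as $c+c'\partial_t+\sum A_iD_i+A'P$, with $c,c'\in\mathcal S$ and $A_i,A'\in\mathcal O$. Hence $\|AZ^I\chi\|_{L^2}\lesssim1$.

Lemma 7(iii) now gives $\|AZ^I\chi\|_{L^6}\lesssim1$ for $|I|\le1$. A second application, using (7.5), gives $\|A\chi\|_{L^\infty}\lesssim1$. Thus $\chi\in\mathcal X(1)$ and $\|A\psi\|_{L^\infty}\lesssim1$. It follows that $w=O_\infty(t^{-3/2})$ and $\mathcal N=O_\infty(1)$.

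*Step 2: the normal form remainder.* We claim that
$$\mathcal I\psi=O_6(t^{-1}),\qquad\mathcal I^2\psi=O_2(t^{-3/2}).\tag{7.7}$$
Write
$$t^{-1}Z\psi=t^{-1}Z\chi+t^{-1}Zw .$$
The last term is $O_\infty(t^{-3/2})$, since $t^{-1}Z\in\mathcal O$. The first bound in (7.7) now follows from Step 1, (7.3) and (5.2).

For the second bound, $\mathcal I^2$ is contained in the sum of the following five classes.

- The classes $\mathcal H\mathcal I$ and $\mathcal Jt^{-1}=t^{-1}\mathcal J$ map $\psi$ to $O_6(t^{-2})$, by the first bound.
- Consider $\mathcal J\mathcal H\mathcal O$. Moving the factor $\varrho\in\mathcal H$ to the left gives an element of $\mathcal H\mathcal J$, plus terms containing $D^I\varrho$ with $|I|\ge1$. Applied to $\psi$, the latter are $O_2(t^{-3/2})$ by (5.2).
- Consider $\mathcal JP$. By (7.1) and (7.2), $P\psi\in(t^{-1}\mathcal O+\mathcal H\mathcal O)\psi+O_\infty(t^{-3/2})$. This reduces to the previous cases.
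- Consider $\mathcal Jt^{-1}Z$. By Step 1 and (7.6), $\mathcal JZ\chi=O_2(t^{-1})$. So $\chi$ contributes $O_2(t^{-2})$, while $w$ contributes $O_\infty(t^{-3/2})$.

This proves (7.7). By Hölder's inequality, every element of $\mathcal Q^2$ is $O_2(t^{-3/2})$.

*Step 3: the equation for $\chi$.* Combine (7.1), Lemma 8 and Step 2. In the collinear terms replace $\psi$ by $\chi$, at a cost $O_\infty(t^{-3})$. We obtain
$$P\chi_\xi=(P-\mathcal L)\chi_\xi-t^{-3/2}\sum_{\substack{\xi_1+\xi_2=\xi\\ \xi_1\wedge\xi_2=0}}\mathcal B(\chi_{\xi_1},\chi_{\xi_2})+O_2(t^{-3}).$$

By (7.2), the first term belongs to $\mathcal X(t^{-1-3\kappa})$. In the sum, $\xi$, $\xi_1$ and $\xi_2$ lie on one line and so have the same fields $Z$. The second term therefore belongs to $\mathcal X(t^{-3/2})$. On the last term each $Z$ costs at most $t^{1-\delta}$, so two of them give $O_2(t^{-1-2\delta})$.

Hence $Z^IP\chi=O_2(t^{-1-3\kappa})$ for $|I|\le2$. Lemma 7(ii) then gives $\mathsf n\lesssim t^{-1-2\kappa}$.

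Together with $\mathsf n\lesssim\varepsilon_0t^C$, this implies $\mathsf n\le\frac12t^{-1-\kappa}$ for small $\varepsilon_0$, uniformly in $t'$. By continuity we may take $t'=t_*$. ∎

Since $\mathcal O$ contains the powers of $\Xi$, we can sum over $\xi$ and obtain
$$\sum_{|I|\le2}|D^I\phi|\lesssim t^{-3/2}.\tag{7.8}$$

## 8. The invariant part

**Proposition 10.** *We have $\|r\|_{(1+\theta)}\lesssim t^{-1+\kappa/2}$.*

*Proof.* Call a function of $(t,x)$ *negligible* if it is $O_2(t^{-2+2\kappa})$. Since $(1+\theta)(1-\delta)\le1-\delta/2$, rule (R2) shows that a negligible function has $H^{1+\theta}$ norm $\lesssim t^{-1}$.

*Step 1: the equation for $r$.* Average the Taylor expansions of $\mathcal R(h)=0$ and $\mathcal C(h)=0$ about $u$. Since $\phi=O_\infty(t^{-3/2})$,
$$\mathcal E(u)=t^{-1}\sum_{\xi\ne0}\mathcal B(\psi_\xi,\psi_{-\xi})+O_\infty(t^{-2}).$$

The remainder $\mathcal E(u)-\mathcal E(v)-\mathcal E'(v)r$ is pointwise bounded by a constant times
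$$|r|^2+|\Gamma r|^2+|r|\sum_i|e_i\Gamma r| .$$
It is negligible, by (B3), $H^2\subset L^\infty$ and $H^1\subset L^4$. Using (4.1), we get
$$(\mathcal E'(v)+\Pi)r=t^{-1}\sum_{\xi\ne0}\mathcal B(\psi_\xi,\psi_{-\xi})+\Pi\rho+\text{negligible}.\tag{8.1}$$

*Step 2: the oscillating terms.* We use the classes $\mathcal Q^k$ for the pair $(\xi,-\xi)$. By Proposition 9, elements of $\mathcal Q^1$ are $O_2(t^{-1})$. By Lemma 6, $\mathcal B(\psi_\xi,\psi_{-\xi})$ equals, modulo $\mathcal Q^1$, a sum of terms
$$c\,(\pi^\iota\psi_\xi)(\pi^{\iota'}\psi_{-\xi}),\qquad c\in\mathcal S .$$

If $\iota=\iota'$, then (5.4) gives
$$|G(\ell_\xi^\iota,\ell_{-\xi}^\iota)|=|G(\ell_\xi^+,\ell_\xi^-)|\simeq|\xi|^2 .$$
By (7.4), the sum of all these terms equals $-PW+O_2(t^{-1})$, for some $W=O_\infty(1)$ independent of $y$.

Put $w_0=t^{-3}W$. Both $w_0$ and $\Gamma w_0$ are negligible, so $\|w_0\|_{(1+\theta)}\lesssim t^{-1}$. By (5.1), $G(v)-G(U)=O_\infty(t^{-1+\kappa})$. Hence
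$$(\mathcal E'(v)+\Pi)w_0=-t^{-1}PW+\text{negligible}.$$

In the terms with $\iota'=-\iota$ we may replace $\psi$ by $\chi$, since $w=O_\infty(t^{-3/2})$. Equation (8.1) becomes
$$(\mathcal E'(v)+\Pi)(r-w_0)=t^{-1}\sum c\,\Theta+\Pi\rho+\text{negligible},\tag{8.2}$$
where $c\in\mathcal S$ and
$$\Theta=(\pi^\iota\chi_\xi)(\pi^{-\iota}\chi_{-\xi}).$$
The sum runs over $\xi$, signs and components.

*Step 3: the resonant terms.* The two factors of $\Theta$ have the same fields $Z$, so $\Theta\in\mathcal X(1)$. Their phases cancel, by (5.4). Therefore (6.3) gives
$$\partial_t\Theta\in(\mathcal J\chi_\xi)(\mathcal O\chi_{-\xi})+(\mathcal O\chi_\xi)(\mathcal J\chi_{-\xi}).$$
Proposition 9 and (7.5) give $\mathcal J\chi=O_4(t^{-1})$ and $Z\mathcal J\chi=O_2(t^{-1})$. Hence $\dot\Theta$ and $Z_i\dot\Theta$ are $O_2(1)$.

The function $\Theta$ is independent of $y$, so
$$e_i\Theta=Z_i\Theta-\beta_i\dot\Theta .$$
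The last term is $O_2(t^{-\delta})$, so by (R2) it is bounded in $H^\theta$. For the first term we have
$$e_jZ_i\Theta=Z_jZ_i\Theta-\beta_j\big(Z_i\dot\Theta+\dot\beta_i\dot\Theta\big)=O_2(1).$$
These estimates tolerate fixed powers of $\Xi$. Consequently
$$\sum\|c\,\Theta\|_{H^{1+\theta}}\lesssim t^{C/N}.$$

*Step 4: conclusion.* By Step 3 and Lemma 4, the right side of (8.2) has $H^{1+\theta}$ norm $\lesssim t^{-1+\kappa/4}$. By Lemma 3, $\mathcal E'(v)=\mathsf L+\mathsf R$ with $\mathsf R$ admissible in Lemma 1. Apply Lemma 1(i) with $s=1+\theta$ and $\alpha'=1-\kappa/2$, and add back $w_0$. ∎

## 9. Proof of the theorem

**Closing the bootstrap.** By (B3), $\Gamma r=O_6(t^{-1+\kappa})$. Apply the inequality
$$\|f\|_{L^\infty(M)}\lesssim\|f\|_{L^6}^{1/2}\|f\|_{W^{1,6}}^{1/2}$$
together with (R1). This gives $\Gamma r=O_\infty(t^{-1/2-\delta/2+\kappa})$, and hence $|Dr|+|D^2r|\lesssim t^{-3/2}$.

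Since $h=v+r+\phi$, Lemma 3 and (7.8) yield
$$|Dh|\lesssim t^{-1-\min(\alpha,1/2)}\le t^{-1-2\delta},\qquad|D^2h|\lesssim t^{-3/2}.\tag{9.1}$$

The bounds (9.1), (7.8) and Proposition 10 have strictly better exponents than the decay assumptions (B1)–(B3). Their constants are independent of $t_*$ and $\varepsilon_0$. Choose $t_1=t_1(\varepsilon)\ge2$ so large that, for $t\ge t_1$, they improve those assumptions by a factor $\frac12$ and give $|h(t)-h(t_1)|\le\varepsilon/4$.

By Cauchy stability, $h$ exists on $[1,t_1]$ for small $\varepsilon_0$, and tends to zero there in $C^{N/2}$ as $\varepsilon_0\to0$. The same holds for $v$, which is obtained on this interval from finitely many Cauchy problems whose data and sources tend to zero.

So for small $\varepsilon_0$ all of (B1)–(B3) improve by a factor $\frac12$ on $[1,t_*]$. By continuity and the continuation criterion, $h$ and $v$ exist for all $t\ge1$, and all the estimates above hold globally.

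**Asymptotics.** By Lemma 3, $\bar v$ converges to some $h_\infty\in\mathcal K$, and $|v-h_\infty|\lesssim t^{-\alpha}$. With (B3) and (7.8), this gives $|h-h_\infty|\lesssim t^{-\alpha}$. Define $c_\infty$ and $\mathfrak f_\infty$ by
$$\bar g+h_\infty=c_\infty\eta+\mathfrak f_\infty .$$
Since $\bar\nabla g=\bar\nabla(h-h_\infty)$, the estimates (9.1) give
$$|\bar\nabla g|\lesssim t^{-1-\min(\alpha,1/2)},\qquad|\bar\nabla^2g|\lesssim t^{-3/2}.$$
As $\bar g$ is flat, the curvature bound follows. This proves (b). Part (c) is (7.8).

**Completeness.** Every future-directed causal vector $\upsilon=\upsilon^aD_a$ satisfies $|\upsilon|\lesssim\upsilon^0$. Since $\Sigma$ is compact, the slices $\{t=\text{const}\}$ are Cauchy surfaces, and $t\to\infty$ along every future-inextendible causal curve.

Along a future-directed causal geodesic with tangent $\upsilon$ and affine parameter $s$,
$$\frac{d\upsilon^0}{ds}=-t^{-1}\sum_i(\upsilon^i)^2+O\big(|\bar\nabla g|\,|\upsilon|^2\big),\qquad\frac{dt}{ds}=\upsilon^0 .$$
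So $\frac d{dt}\log\upsilon^0$ is bounded above by a constant times $t^{-1-2\delta}$. Hence $\upsilon^0$ is bounded, and $s=\int dt/\upsilon^0$ diverges. The spacetime is future causally geodesically complete.

Finally, every point to the future of the initial slice in the maximal development lies on a timelike geodesic issuing from that slice. This geodesic is complete in the spacetime constructed above, so the point belongs to it. The constructed spacetime is therefore the whole future development. This proves (a). ∎
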